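# A Mantel theorem for tight cycles of every uniformity

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $C_\ell^r$ be the $r$-uniform tight cycle of length $\ell$. We prove that its Turán density is at most $1/2$ for every $r$ and every $\ell\ge(2r)^{2r}$, with equality if and only if $r/\gcd(r,\ell)$ is even. Nonzero Turán densities of tight cycles were previously known only for $r\le4$. In the case of equality we also prove stability and determine, for large $n$, the largest $n$-vertex hypergraphs with no homomorphic copy of $C_\ell^r$. In the remaining cases we determine the density up to an error exponentially small in $r/\gcd(r,\ell)$. The proof rests on a rank argument in characteristic two and uses no computer calculation.

## 1. Introduction

An *$r$-graph* is an $r$-uniform hypergraph. The *Turán density* of an $r$-graph $F$ is $\pi(F)=\lim_{n\to\infty}\mathrm{ex}(n,F)/\binom nr$, where $\mathrm{ex}(n,F)$ is the largest number of edges in an $F$-free $r$-graph on $n$ vertices. For $\ell>r$, the *tight cycle* $C_\ell^r$ has vertex set $\mathbb Z_\ell$, and its edges are the sets of $r$ consecutive vertices. Throughout, we write
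$$m=\frac{r}{\gcd(r,\ell)}.$$

### Previous results

If $r\mid\ell$, then $\pi(C_\ell^r)=0$ by a theorem of Erdős [3]. Odd cycles in graphs have Turán density $1/2$. For hypergraphs, the following was known.

* **Uniformity three.** Kamčev, Letzter and Pokrovskiy [7] proved that $\pi(C_\ell^3)=2\sqrt3-3$ for all large $\ell$ with $3\nmid\ell$, matching a construction of Mubayi and Rödl [10]. Using flag algebras, Bodnár, León, Liu and Pikhurko [1] extended this to all such $\ell\ge7$.
* **Uniformity four.** Sankar [12] proved that $\pi(C_\ell^4)=1/2$ for all large $\ell$ with $4\nmid\ell$, together with stability and an exact result for homomorphic copies. Using flag algebras, Chen, Hou, Liu, Zhang and Zhao [2] obtained the same density for all $\ell\ge10$ with $\ell\equiv2\pmod4$.
* **General uniformity.** Sankar [12] characterised the $r$-graphs with no homomorphic copy of a tight cycle in a given residue class of lengths. In her framework, the resulting extremal problem must be solved separately for each class. Densities for general $r$ were known only under extra hypotheses on the host: large minimum codegree (Han, Lo and Sanhueza-Matamala [5]; Ma and Rong [9]) or uniform density (Lamaison, Sun and Zhou [8]).

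To our knowledge, $\pi(C_\ell^r)$ was not known for any $r\ge5$ and any $\ell$ with $r\nmid\ell$. See the introduction of [8] for a recent account.

### New results

**Theorem 1.** *Let $r\ge3$ and $\ell\ge(2r)^{2r}$.*

*(a) If $m$ is even, then $\pi(C_\ell^r)=\frac12$.*

*(b) If $m$ is odd, then*
$$\frac12-\frac32e^{-m/2}\le\pi(C_\ell^r)\le\frac12-c_r,$$
*where $c_r>0$ depends only on $r$. If moreover $m=r$, then $\pi(C_\ell^r)\ge\frac12-\frac1{3^r-1}$.*

Thus long tight cycles of odd length have density $1/2$ in every even uniformity. When $r$ is a power of two, the density of every long $r$-uniform tight cycle is now determined. For $r=5$ and long cycles with $5\nmid\ell$, we get $0.4958<\pi(C_\ell^5)<0.5$.

The upper bound holds in a form with no error term, like Mantel's theorem. A *closed walk of length $\ell$* in an $r$-graph is a cyclic sequence of $\ell$ vertices, not necessarily distinct, in which every $r$ consecutive terms form an edge. Equivalently, it is a homomorphism from $C_\ell^r$.

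**Theorem 2.** *Let $r\ge2$. Every $r$-graph with $n$ vertices and more than $n^r/(2\cdot r!)$ edges has a closed walk of every length $\ell\ge(2r)^{2r}$.*

For a partition $V=X\cup Y$, let $\mathbb O(X,Y)$ be the $r$-graph of all $r$-sets that meet $X$ in an odd number of vertices.

**Theorem 3.** *Fix $r\ge3$ and $\ell\ge(2r)^{2r}$ with $m$ even.*

*(a) Every $C_\ell^r$-free $r$-graph with $n$ vertices and $(\frac12-o(1))\binom nr$ edges differs in $o(n^r)$ edges from some $\mathbb O(X,Y)$ with $|X|=(\frac12+o(1))n$.*

*(b) For large $n$, every largest $n$-vertex $r$-graph with no closed walk of length $\ell$ is of the form $\mathbb O(X,Y)$.*

### Method

Following Sankar [12], we study the action of $S_r$ on the tight components of ordered edges. The new ingredient is Lemma 4. It shows that if no component is fixed by all of $S_r$, then the $(r-1)$-tuples of codegree at most $n/2-t$ are at least as numerous as those of codegree at least $n/2+t$, for every $t>0$. The cancellation around four-cycles in its proof was inspired by Huang's proof of the sensitivity conjecture [6].

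To pass to a single cycle length, we delete edges through sets of small codegree and so bound the diameter of the components, as in [7, 12]. A strengthened form of our inequality pays for all the deleted edges, so this step loses nothing.

The only outside result we need is the following standard consequence of Erdős's theorem [3] and the hypergraph removal lemma [4, 11]; see [1, Section 2].

**Fact.** *For fixed $r$ and $\ell$, one can destroy all closed walks of length $\ell$ in a $C_\ell^r$-free $r$-graph on $n$ vertices by deleting $o(n^r)$ edges.*

## 2. Lower bounds

The constructions are variants of those in [5, 10]. Consider a closed walk $(v_i)_{i\in\mathbb Z_\ell}$ in $\mathbb O(X,Y)$. For consecutive edges $e$ of the walk, the odd numbers $|e\cap X|$ differ by at most one. Hence they all equal the same odd number $a$. Double counting gives
$$\ell a=r\,|\{i:v_i\in X\}|,\qquad\text{so}\qquad m\mid a. \tag{1}$$
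If $|X|=(p+o(1))n$, then $\mathbb O(X,Y)$ has density $\frac12(1-(1-2p)^r)+o(1)$.

If $m$ is even, then (1) is impossible. Taking $p=1/2$ gives $\pi(C_\ell^r)\ge1/2$.

If $m$ is odd, keep only the edges with $|e\cap X|<m$. Again (1) is impossible. For $p=m/(4r)$ we have $(1-2p)^r\le e^{-m/2}$ and
$$\Pr(\mathrm{Bin}(r,p)\ge m)\le4^{-m}(1+3p)^r\le(e^{3/4}/4)^m\le e^{-m/2}.$$
Hence $\pi(C_\ell^r)\ge\frac12-\frac32e^{-m/2}$.

If $m=r$ is odd, then (1) forces a closed walk of length $\ell$ to lie inside $X$. We may therefore replace the edges inside $X$ by a smaller copy of the same construction, and iterate. For every $p\in(0,1)$ this gives
$$\pi(C_\ell^r)\ge\frac{\frac12(1-(1-2p)^r)-p^r}{1-p^r}=\frac12-\frac{(1-2p)^r+p^r}{2(1-p^r)}. \tag{2}$$
At $p=1/3$ the right side is $\frac12-\frac1{3^r-1}$. This proves all the lower bounds in Theorem 1.

## 3. A rank lemma

Let $V$ be a finite set. Two points of $V^k$ are *adjacent* if they differ in exactly one coordinate. Write $x^{i\to w}$ for the point obtained from $x$ by replacing its $i$th coordinate by $w$. The *$i$-line* through $x$ is $L_i(x)=\{x^{i\to w}:w\in V\}$.

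Two distinct non-adjacent points have exactly two common neighbours if they differ in exactly two coordinates. Otherwise they have none.

**Lemma 4.** *Let $P,Q\subseteq V^k$ be disjoint, and let $c:P\to[k]$ be a colouring such that:*

*(i) for each $x\in P$, the line $L=L_{c(x)}(x)$ satisfies $|L\cap P|\le|L\cap Q|$;*

*(ii) any two points of $P$ with different colours are non-adjacent and have an even number of common neighbours in $Q$.*

*Then $|P|\le|Q|$.*

*Proof.* Take an indeterminate $z_i(u,v)=z_i(v,u)$ for each $i\in[k]$ and each unordered pair of distinct $u,v\in V$. We work in the polynomial ring over $\mathbb F_2$ in these indeterminates. Define a $P\times Q$ matrix $M$ by
$$M(x,y)=\begin{cases}z_i(x_i,y_i)&\text{if $x$ and $y$ differ exactly in coordinate $i$},\\0&\text{if $x$ and $y$ are not adjacent.}\end{cases}$$
We show that $\det(MM^{\mathsf T})\ne0$. Then $M$ has rank $|P|$ over the field of fractions, so $|P|\le|Q|$.

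Let $x,x'\in P$ have different colours. The entry $(MM^{\mathsf T})(x,x')$ is a sum over their common neighbours in $Q$. By (ii), it has either no terms or two terms. In the latter case $x$ and $x'$ differ in exactly two coordinates $i,j$, and both terms equal $z_i(x_i,x_i')z_j(x_j,x_j')$. So the entry is zero in both cases. Thus $MM^{\mathsf T}$ is block diagonal, with one block $G_j$ for each nonempty colour class $P_j=c^{-1}(j)$.

It remains to show that $\det G_j\ne0$. In $G_j$, set all the indeterminates $z_i(u,v)$ with $i\ne j$ to zero. If a $j$-line $L$ meets $P_j$, then $L\cap P\subseteq P_j$ by (ii). So $G_j$ becomes the direct sum, over these lines, of the matrices $M_LM_L^{\mathsf T}$, where
$$M_L=\big(z_j(x_j,y_j)\big)_{x\in L\cap P,\ y\in L\cap Q}.$$
The entries of $M_L$ are distinct indeterminates, because $P\cap Q=\emptyset$. By (i), $M_L$ has at least as many columns as rows, so it can be specialised to $(I\ \ 0)$. Hence $\det(M_LM_L^{\mathsf T})$ is a nonzero polynomial. Different lines may share indeterminates, but a product of nonzero polynomials is nonzero. Therefore $\det G_j\ne0$. ∎

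A product construction turns a surplus on each line into a global surplus.

**Lemma 5.** *Let $\theta\in(0,1)$ be rational. Let $P,Q\subseteq V^k$ be disjoint, and let $c:P\to[k]$ be a colouring such that:*

*(i′) for each $x\in P$, the line $L=L_{c(x)}(x)$ satisfies $(1+\theta)|L\cap P|\le(1-\theta)|L\cap Q|$;*

*(ii′) any two points of $P$ with different colours are non-adjacent, and all their common neighbours lie in $Q$.*

*Then $|Q|-|P|\ge\theta^k(|Q|+|P|)$.*

*Proof.* Choose a finite set $U$ and a function $\sigma:U\to\{\pm1\}$ with mean $\theta$. For $u\in U^k$ put $\sigma(u)=\prod_i\sigma(u_i)$; this has mean $\theta^k$. In $(V\times U)^k=V^k\times U^k$, let
$$P'=P\times\{u:\sigma(u)=1\},\qquad Q'=Q\times\{u:\sigma(u)=-1\}.$$
Give $(x,u)\in P'$ the colour $c(x)$. We check the hypotheses of Lemma 4.

Let $L'$ and $L$ be the $c(x)$-lines through $(x,u)$ and $x$, respectively. Then
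$$|L'\cap P'|\le\tfrac{1+\theta}2|U|\,|L\cap P|\le\tfrac{1-\theta}2|U|\,|L\cap Q|\le|L'\cap Q'|,$$
which is (i).

Now let $(x,u),(x',u')\in P'$ have different colours. By (ii′), $x$ and $x'$ differ in at least two coordinates, so the two points are non-adjacent. Suppose they have common neighbours. Then they have exactly two, say $(y,v)$ and $(y',v')$, and $y,y'$ are the common neighbours of $x,x'$. Hence $y,y'\in Q$. Also $\sigma(v)\sigma(v')=\sigma(u)\sigma(u')=1$. So either both common neighbours lie in $Q'$ or neither does, which is (ii).

Lemma 4 gives $|P'|\le|Q'|$, that is, $(1+\theta^k)|P|\le(1-\theta^k)|Q|$. ∎

## 4. An inequality for codegrees

Let $H$ be an $r$-graph on a set $V$ of $n$ vertices, and let $A\subseteq V^r$ be the set of all orderings of its edges. A *component* of $H$ is a connected component of $A$ under the adjacency of Section 3. Distances between points of $A$ are measured along paths inside $A$.

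The group $S_r$ acts on $V^r$ by permuting coordinates. It preserves $A$ and adjacency, so it permutes the components. Call a component *symmetric* if it is fixed, as a set, by all of $S_r$.

For $T\in V^{r-1}$ define
$$N(T)=\{w\in V:(T,w)\in A\},\qquad h(T)=1-\frac{2|N(T)|}n\in[-1,1].$$
Probabilities and expectations involving $h$ refer to a uniformly random $T\in V^{r-1}$. Put
$$\beta(H)=\mathbb E\,h=1-\frac{2\cdot r!\,e(H)}{n^r}.$$

**Theorem 6.** *If $H$ has no symmetric component, then $\beta(H)\ge\frac1r\,\mathbb E|h|^r$.*

*Proof.* The transpositions $(j\ r)$ with $j\in[r-1]$ generate $S_r$. So for each component $C$ we can choose $j(C)\in[r-1]$ such that $(j(C)\ r)$ does not fix $C$.

If $N(T)\ne\emptyset$, the points $(T,w)$ with $w\in N(T)$ lie in a single component, which we call $C(T)$.

Fix a rational $\theta\in(0,1)$ and let
$$P=\{T:h(T)\le-\theta\},\qquad Q=\{T:h(T)\ge\theta\}.$$
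Give $T\in P$ the colour $j(C(T))$. We use the following observation:
$$\text{if $T\in P$ is adjacent to $T'\notin Q$, then $C(T')$ is defined and equals $C(T)$.} \tag{3}$$
Indeed, $h(T)+h(T')<0$, so $|N(T)|+|N(T')|>n$. Hence some $w$ lies in $N(T)\cap N(T')$, and $(T,w)$ and $(T',w)$ are adjacent points of $A$.

By (3), two points of $P$ that are adjacent, or that have a common neighbour outside $Q$, have the same colour. This is condition (ii′).

For (i′), let $T\in P$ have colour $j$, and let $w\in N(T)$. Swapping coordinates $j$ and $r$ of $(T,w)$ gives $(T^{j\to w},T_j)$. Therefore
$$C(T^{j\to w})=(j\ r)\,C(T)\ne C(T),$$
and (3) implies $T^{j\to w}\in Q$. So the line $L=L_j(T)$ satisfies
$$|L\cap Q|\ge|N(T)|\ge\tfrac{1+\theta}2n,\qquad\text{and hence}\qquad|L\cap P|\le\tfrac{1-\theta}2n.$$
This gives (i′).

Lemma 5, with $k=r-1$, now yields
$$\Pr(h\ge\theta)-\Pr(h\le-\theta)\ge\theta^{r-1}\Pr(|h|\ge\theta).$$
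Since $h$ takes finitely many values, this extends by continuity to all but finitely many real $\theta\in(0,1)$. Integrating over $(0,1)$ gives $\mathbb E\,h\ge\frac1r\mathbb E|h|^r$. ∎

The exponent $r$ is best possible for even $r$. For $\mathbb O(X,Y)$ with $|X|=pn$, both $\mathbb E\,h$ and $\mathbb E|h|^r$ tend to $(1-2p)^r$.

## 5. Proof of Theorem 2

Let $\rho(x_1,\dots,x_r)=(x_2,\dots,x_r,x_1)$ be the cyclic shift.

**Lemma 7.** *Let $\ell>r$. If $\rho^\ell$ fixes a component of diameter at most $\ell/r$, then $H$ has a closed walk of length $\ell$.*

*Proof.* Write $\ell=tr+s$ with $0\le s<r$. Take $x$ in the component and put $y=\rho^{-s}x$, which lies in the same component. There are points $x=x^0,x^1,\dots,x^t=y$ of $A$ such that consecutive ones are equal or adjacent.

Concatenate these tuples and append $y_1,\dots,y_s$. Any $r$ consecutive entries of the resulting word are a rearrangement of some $x^i$, so they form an edge. The word has length $\ell+r$, begins with $x$, and ends with $\rho^sy=x$. Its first $\ell$ entries therefore form a closed walk. ∎

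Set $\delta=1/(4r^2)$. The *codegree* of an $(r-1)$-set is the number of edges containing it. We *clean* $H$ as follows: while some $(r-1)$-set has codegree strictly between $0$ and $\delta n$, select such a set and delete all edges containing it. Denote the resulting $r$-graph by $H^*$, and let $A^*$ and $h^*$ be the corresponding objects. Every line that meets $A^*$ contains at least $\delta n$ points of $A^*$.

**Proposition 8.** *Suppose that $H$ has no closed walk of length $\ell$, where $\ell\ge(2r)^{2r}$. Then $\rho^\ell$ fixes no component of $H^*$, and*
$$\tfrac1r\,\mathbb E|h^*|^r\le\beta(H^*)\le2\beta(H). \tag{4}$$

*Proof.* For $x\in A^*$, let $R(x)$ be the set of $T\in V^{r-1}$ such that $(T,x_r)$ lies in $A^*$ at distance at most $r-1$ from $x$. Replacing the first $r-1$ coordinates of $x$ one at a time shows that $|R(x)|\ge(\delta n)^{r-1}$. If $R(x)$ meets $R(x')$, then $x$ and $x'$ are at distance at most $2r-1$.

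A shortest path of length $D$ contains more than $D/(2r)$ points at pairwise distance at least $2r$. Their sets $R(x)$ are disjoint, so $D<2r\delta^{1-r}$. Thus
$$rD<2r^2(4r^2)^{r-1}<\ell.$$
By Lemma 7, $\rho^\ell$ fixes no component of $H^*$. In particular no component of $H^*$ is symmetric, and Theorem 6 gives the first inequality in (4).

Let $\zeta=\Pr(h^*=1)$. By that inequality, $\zeta\le r\beta(H^*)$. Each set selected during cleaning is selected only once, and all its $(r-1)!$ orderings have $h^*=1$. So there are at most $\zeta n^{r-1}/(r-1)!$ steps, each deleting fewer than $\delta n$ edges. Consequently
$$\beta(H^*)-\beta(H)\le2r\delta\zeta=\frac{\zeta}{2r}\le\frac{\beta(H^*)}2,$$
which is the second inequality. ∎

By (4), an $r$-graph with no closed walk of length $\ell\ge(2r)^{2r}$ has $\beta(H)\ge0$, that is, $e(H)\le n^r/(2\cdot r!)$. This proves **Theorem 2**. Together with the Fact and Section 2, it also proves **Theorem 1(a)**.

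## 6. Hypergraphs of density close to one half

In this section and the next, $r\ge3$ is fixed and asymptotic notation refers to a sequence of $r$-graphs. "Almost all" means all but an $o(1)$ proportion. For $U,W\subseteq V$, we write $U\approx W$ if $|U\triangle W|=o(n)$.

We will use the following observation, proved by changing the coordinates one at a time.

**(R)** Let $F$ be a function on $V^k$, with $k$ fixed. Suppose that for each $i$, resampling coordinate $i$ of a uniformly random point changes $F$ with probability $o(1)$. Then $F$ agrees at two independent random points with probability $1-o(1)$. In particular, $F$ is constant on almost all of $V^k$.

**Proposition 9.** *Consider a sequence of $r$-graphs $H$ with $\beta(H)\to0$. Suppose that each has no closed walk of some length $\ell\ge(2r)^{2r}$, which may vary along the sequence. Then $m$ is eventually even. Moreover, both $H$ and $H^*$ differ in $o(n^r)$ edges from some $\mathbb O(X,Y)$ with $|X|=(\frac12+o(1))n$.*

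*Proof.* By (4), cleaning deletes $o(n^r)$ edges, and $\mathbb E|h^*|=o(1)$. Tuples with a repeated entry have $h^*=1$, so $n\to\infty$. All components below are components of $H^*$.

For $x\in V^r$, let $N_i(x)=\{w:x^{i\to w}\in A^*\}$. Call $x$ *regular* if $\big||N_i(x)|-n/2\big|\le\eta n$ for every $i$. We let $\eta\to0$ slowly enough that almost all points of $V^r$ are regular. Define $g:V^r\to\{\pm1\}$ to be $-1$ on $A^*$ and $1$ elsewhere. This function is symmetric in its arguments.

**Step 1: neighbourhoods at a regular edge.** For a component $C$, write $i\sim_Cj$ if $i=j$ or the transposition $(i\ j)$ fixes $C$. This is an equivalence relation on $[r]$. It has at least two classes, since $C$ is not symmetric.

Let $x\in C$ and $i\ne j$. If $w\in N_i(x)\cap N_j(x)$, then $x^{i\to w}\in C$ is adjacent to $(i\ j)x^{j\to w}\in(i\ j)C$, so $i\sim_Cj$. Hence, for regular $x\in C$,
$$i\not\sim_Cj\quad\Longrightarrow\quad N_i(x)\approx V\setminus N_j(x).$$
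In particular, if $1\not\sim_C2$, then $N_1(x)\approx V\setminus N_2(x)$. If $1\sim_C2$, then comparing both with an index in another class gives $N_1(x)\approx N_2(x)$.

**Step 2: link graphs.** For almost all $S\in V^{r-2}$, the point $(u,v,S)$ is regular for almost all $(u,v)$. Fix such an $S$. Let $\Gamma$ be the graph with edges $uv$ for $(u,v,S)\in A^*$, and write $\Gamma(v)$ for the neighbourhood of $v$. Almost all vertices of $\Gamma$ have degree $(\frac12+o(1))n$.

Choose $u_0$ such that $(u_0,v,S)$ is regular for almost all $v$, and let $W=\Gamma(u_0)$. Then $|W|=(\frac12+o(1))n$. The points $(u_0,v,S)$ with $v\in W$ lie in a single component. So by Step 1, one of the following holds.

* $\Gamma(v)\approx V\setminus W$ for almost all $v\in W$. Then almost all $v\notin W$ are joined to almost all of $W$, and their degrees force $\Gamma(v)\approx W$.
* $\Gamma(v)\approx W$ for almost all $v\in W$. Then almost all $v\notin W$ have $o(n)$ neighbours in $W$, and their degrees force $\Gamma(v)\approx V\setminus W$.

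Thus $\Gamma$ is within $o(n^2)$ edges of a complete bipartite graph or of its complement. It follows in both cases that
$$g(u,v,S)\,g(u',v,S)=g(u,v',S)\,g(u',v',S) \tag{5}$$
for almost all $(u,u',v,v')$.

**Step 3: a global partition.** Take $u,u'\in V$ and $T\in V^{r-1}$ at random. By (5) and the symmetry of $g$, resampling any one coordinate of $T$ changes $g(u,T)g(u',T)$ with probability $o(1)$. Resampling all coordinates in turn, we get
$$g(u,T)\,g(u',T)=g(u,T')\,g(u',T')$$
for almost all $(u,u',T,T')$.

Fix $T'$ such that this holds for almost all $(u,u',T)$ and $h^*(T')=o(1)$. Define $\chi(u)=g(u,T')$, and put $X=\chi^{-1}(-1)$ and $Y=\chi^{-1}(1)$. Both sets have size $(\frac12+o(1))n$.

The function $g(x)\prod_i\chi(x_i)$ changes with probability $o(1)$ when the first coordinate is resampled. By symmetry the same holds for every coordinate, so by (R) the function is constant on almost all of $V^r$.

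For $I\subseteq[r]$, define the *cell*
$$K_I=\{x\in V^r:x_i\in X\text{ if and only if }i\in I\}.$$
We have shown that, up to $o(n^r)$ points, $A^*$ is the union of the cells $K_I$ for which $|I|$ has one particular parity. Call these cells *full*.

**Step 4: the parity.** Let $K_I$ be full. Join two independent uniform points of $K_I$ by changing the coordinates one at a time. Each point on this path is uniform in $K_I$, so the whole path lies in $A^*$ with probability $1-o(1)$. Hence a single component $C_I$ contains almost all of $K_I$. Every permutation that preserves $I$ preserves $K_I$, and so fixes $C_I$.

The orbits of $\rho^\ell$ on $[r]$ have size $m$. Since $\rho^\ell$ fixes no component, $K_I$ is not full when $I$ is a union of orbits. Taking $I=\emptyset$ shows that the full cells are those with $|I|$ odd. Taking $I$ to be one orbit then shows that $m$ is even. ∎

By Propositions 8 and 9, there is $c_r>0$ such that $\beta(H)\ge2c_r$ whenever $H$ has no closed walk of some length $\ell\ge(2r)^{2r}$ for which $m$ is odd. Together with the Fact, this completes the proof of **Theorem 1(b)**. The Fact and Proposition 9 also give **Theorem 3(a)**.

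## 7. Proof of Theorem 3(b)

Since $m$ is even, $r$ is even and at least $4$. Let $H$ be a largest $n$-vertex $r$-graph with no closed walk of length $\ell$, and let $n\to\infty$. By Section 2 and Theorem 2, $\beta(H)\to0$.

Deleting one vertex and cloning another creates no closed walk of length $\ell$. By maximality, any two degrees in $H$ therefore differ by at most $\binom{n-2}{r-2}$. So every vertex has degree $(\frac12+o(1))\binom n{r-1}$.

Take $X,Y,\chi$ and the components $C_I$ of $H^*$, for $|I|$ odd, from the proof of Proposition 9. The relation $\sim_{C_I}$ has at least two classes, and each of $I$ and $[r]\setminus I$ lies within a class. So these two sets are its classes, and
$$C_I=C_J\quad\Longrightarrow\quad J=I\ \text{ or }\ J=[r]\setminus I. \tag{6}$$

Every line of $V^r$ meets exactly one cell $K_I$ with $|I|$ odd. Call $I$ the *type* of the line, and call the line *typical* if it meets $C_I$. Almost all lines are typical, because $C_I$ contains almost all of $K_I$. All points of $A^*$ on a typical line of type $I$ lie in $C_I$.

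**Step 1: assigning a side to every vertex.** The estimates in this step are uniform in $v\in V$. Let
$$B_v=\{T\in V^{r-1}:(T,v)\in A^*\},$$
and let $B_v'$ consist of those $T\in B_v$ for which the line $\{T\}\times V$ is typical. Then $|B_v\setminus B_v'|=o(n^{r-1})$.

Suppose $T,T'\in B_v'$ differ exactly in coordinate $i$, with $T_i\in X$ and $T_i'\in Y$. The adjacent points $(T,v)$ and $(T',v)$ then give $C_I=C_J$ with $I\triangle J=\{i,r\}$. This contradicts (6), as $r\ge4$. Hence
$$\text{on each line of $V^{r-1}$, the points of $B_v'$ have their varying coordinate all in $X$ or all in $Y$.} \tag{7}$$

Let $\zeta_v$ be the proportion of $S\in V^{r-2}$ with $h^*(S,v)=1$. By (7),
$$|B_v|\le\left(\tfrac12(1-\zeta_v)+o(1)\right)n^{r-1}.$$
During cleaning, at most $\zeta_vn^{r-2}/(r-2)!$ of the selected sets contain $v$, and each removes fewer than $\delta n$ edges. There are $o(n^{r-1})$ other selected sets, and each removes at most one edge containing $v$. Therefore
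$$|B_v|\ge\left(\tfrac12-(r-1)\delta\zeta_v-o(1)\right)n^{r-1}.$$
Since $(r-1)\delta<1/2$, we obtain $\zeta_v=o(1)$ and $|B_v'|=(\frac12+o(1))n^{r-1}$.

By (7), almost every line of $V^{r-1}$ now meets $B_v'$ in almost all of its $X$-half or almost all of its $Y$-half, and nowhere else. Apply (R) to the function $(1-2\cdot\mathbf 1_{B_v'}(T))\prod_i\chi(T_i)$. It shows that, for all but $o(n^{r-1})$ tuples in $B_v$, the number of entries in $X$ has the same parity. Put $v$ in $X'$ if this parity is even, and in $Y'$ if it is odd.

**Step 2: $H^*\subseteq\mathbb O(X',Y')$.** Fix $x\in A^*$ and distinct $i,j\in[r]$. To *refresh* a coordinate of a point of $A^*$ means to move to a uniformly random point of $A^*$ on the line in that direction. There are always at least $\delta n$ choices.

Starting from $x$, refresh in turn all coordinates other than $i$ and $j$, obtaining $y$. Obtain $y'$ from $y$ by refreshing coordinate $j$. Obtain $y''$ from $y$ by refreshing coordinate $i$.

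The coordinates of $y'$ other than the $i$th form a tuple in $B_{x_i}$, and this tuple takes any given value with probability at most $(\delta n)^{1-r}$. So with probability $1-o(1)$, the line $L_i(y')$ is typical and the tuple has the parity assigned to $x_i$ in Step 1. In that case the type $I$ of this line satisfies
$$x\in C_I,\qquad i\in I\iff x_i\in X'.$$
Likewise, with probability $1-o(1)$, the type $J$ of $L_j(y'')$ satisfies
$$x\in C_J,\qquad j\in J\iff x_j\in X'.$$
Fix an outcome for which both hold. The sets $I$ and $J$ agree outside $\{i,j\}$, so (6) gives $I=J$.

By (6), the unordered partition $\{I,[r]\setminus I\}$ depends only on $x$. We have shown that any two indices $i,j$ lie on the same side of it exactly when $x_i,x_j$ lie on the same side of $\{X',Y'\}$. Hence $\{i:x_i\in X'\}$ is $I$ or $[r]\setminus I$. Both have odd size, so $x$ is an ordered edge of $\mathbb O(X',Y')$.

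**Step 3: cleaning deleted nothing.** By Step 2, $\mathbb O(X',Y')$ has density at least $\frac12-o(1)$. As $r$ is even, the density formula in Section 2 gives $|X'|=(\frac12+o(1))n$.

Suppose that cleaning selected $t$ sets. Each lies in $(\frac12+o(1))n$ edges of $\mathbb O(X',Y')$, none of which is in $H^*$. Each edge contains at most $r$ selected sets. So for large $n$, the maximality of $H$ gives
$$e(H^*)+\frac{tn}{3r}\le e(\mathbb O(X',Y'))\le e(H)\le e(H^*)+t\delta n.$$
Since $\delta<1/(3r)$, we have $t=0$. Thus $H=H^*\subseteq\mathbb O(X',Y')$, and equality holds by maximality. ∎

## 8. Concluding remarks

**Cycles minus an edge.** Let $C_\ell^{r-}$ be $C_\ell^r$ with one edge removed. Suppose that $m$ is even and $d=\gcd(r,\ell)>1$. Then $\mathbb O(X,Y)$ is also $C_\ell^{r-}$-free, by the following argument from [9]. All edges of a copy would meet $X$ in the same odd number $a$ of vertices. Sum over the edges whose starting positions form a residue class modulo $d$ that avoids the missing edge. Each vertex is counted $m$ times, so $m\mid(\ell/d)a$. Hence $m\mid a$, a contradiction.

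Theorem 1 therefore gives $\pi(C_\ell^{r-})=1/2$ for all such $\ell\ge(2r)^{2r}$. For $r=4$ this was known [2, 12].

**What remains open.** For odd $m>1$ we have not determined the exact density. For odd $r$ and large $\ell$ coprime to $r$, it is natural to conjecture that (2), optimised over $p$, is sharp; for $r=3$ this is the theorem of [7]. Our length threshold comes only from the diameter bound in Proposition 8, and we expect it to be far from optimal. The argument does not address very short cycles such as $C_5^3$.
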